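\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\zs}{z^{\star}}

\title{A No-go Theorem for Subquadratic Communication\\ in Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two players each hold a Lipschitz convex function of $d$ variables and want to minimize the sum to accuracy $\epsilon$. In 1987 Tsitsiklis and Luo showed that they must exchange $\Omega(d\log(1/\epsilon))$ bits, which is the length of the answer, and gave a protocol whose cost is quadratic in $d$. They left open which dependence is the right one.

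We show that it is quadratic. Even with randomness and unlimited interaction the players need $\Omega(d^2\log(1/\epsilon)/\log^4 d)$ bits, for every $\epsilon$ between $2^{-2^d}$ and $d^{-3}$, and a randomized protocol nearly matches this. The proof shows that a single linear system with polynomial condition number costs almost $d^2$ bits. It then uses the exponential growth of hyperbolic space, following Hamilton and Moitra, to charge this price again at every scale.
\end{abstract}

\section{Introduction}

Large convex programs in machine learning, statistics and control are often split across machines, and then the scarce resource is communication. The basic model is due to Tsitsiklis and Luo \cite{TL}. Alice knows a convex function $f$ on $\R^d$, Bob knows a convex function $g$, and they send each other bits until they agree on an $\epsilon$-minimizer of $f+g$. Local computation is free.

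Tsitsiklis and Luo proved a lower bound of $\Omega(d\log(1/\epsilon))$ by counting possible answers. They matched it in dimension one, and nearly matched it for smooth, strongly convex functions with bounded condition number. For general Lipschitz convex functions their protocol runs a cutting-plane method, which exchanges about $d\log(1/\epsilon)$ subgradients with $d$ coordinates each. This left a gap of a factor of $d$:

\begin{quote}
{\em Can two players minimize a sum of convex functions with a number of bits that is nearly linear in the dimension, or is quadratic communication necessary?}
\end{quote}

\noindent Several restricted forms of the question are understood. Arjevani and Shamir \cite{AS} bound the number of rounds for algorithms that obey a span condition. Braverman, Hazan, Simchowitz and Woodworth \cite{BHSW} show that linear regression takes $\Omega(d)$ gradient queries. Neither result constrains a player who may send an arbitrary function of her input. Dagan, Kur and Shamir \cite{DKS} prove quadratic memory bounds for a single pass over the data. Vempala, Wang and Woodruff \cite{VWW} prove quadratic communication bounds for exact linear algebra, where a solution can itself be $d^2$ bits long. Other work treats the dependence on the number of machines \cite{KA,GLP}. For unrestricted two-player protocols at accuracy $1/\mathrm{poly}(d)$, we know of no earlier lower bound of the form $d^{1+\Omega(1)}$.

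We answer the question, and for randomized protocols we find the dependence on $\epsilon$ as well.

\begin{mainthm}
For $2^{-2^d}\le\epsilon\le d^{-3}$, a randomized protocol that finds an $\epsilon$-minimizer of the sum of two $1$-Lipschitz convex functions on the unit ball of $\R^d$ must exchange
\[
\Omega\left(\frac{d^2\log(1/\epsilon)}{\log^4 d}\right)
\]
bits. Conversely, $O\big(d^2\log(1/\epsilon)\log^2(d\log(1/\epsilon))\big)$ bits suffice.
\end{mainthm}

The two halves are Theorems~\ref{thm:main} and~\ref{thm:upper}. Along the way we show that quadratics with condition number $\kappa$ need $\tilde\Omega(d\min\{\sqrt\kappa,d\})$ bits (Corollary~\ref{cor:quad}). So for $\kappa\le d^2$, no protocol saves more than logarithmic factors over sending the $\tilde O(\sqrt\kappa)$ gradients of Nesterov's method. We do not determine the exact logarithmic factors, and for deterministic protocols a further factor of $\log(1/\epsilon)$ separates our bound from the protocol of \cite{TL}.

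Our starting point is the no-go theorem of Hamilton and Moitra \cite{HM} for acceleration in the hyperbolic plane. They observed that exponential volume growth leaves so many places for the optimum that an algorithm which learns a few bits at a time must pay afresh for each stretch of its journey. That idea has since led to exact-oracle and then tight lower bounds on curved spaces \cite{CB22,CB23,Cr,Wu}. We apply it to a problem in flat space, where the hyperbolic geometry sits above the graph of a quadratic: {\em a paraboloid has room for exponentially many subproblems, and until the players have located the right one, almost nothing they say concerns it.}

In \cite{HM} one stretch costs one query. Here it must cost almost $d^2$ bits although its answer has only $\tilde O(d)$ bits, so counting is not enough. Our second ingredient is an inequality for the minors of a random unitary matrix. It shows that a high coefficient of a characteristic polynomial is nearly uncorrelated with the output of any short protocol, while it is correlated with the solution of a linear system. Harmonic analysis of large rectangles is a familiar method \cite{GKKRW,KR}; what we gain comes from the antisymmetry of determinants. Our passage from one scale to the next also borrows from the lower bounds for pointer chasing \cite{NW} and set disjointness \cite{BJKS}.

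Section~\ref{sec:parab} describes the geometry and Section~\ref{sec:model} the model. Section~\ref{sec:one} proves the lower bound at one scale. Section~\ref{sec:many} repeats it across scales and deduces the main theorem. The protocol is in the appendix.

\section{The Paraboloid}\label{sec:parab}

The region above the graph of a positive definite quadratic on $\R^d$ is projectively equivalent to a ball. It is therefore a Klein model of $(d+1)$-dimensional hyperbolic space, and the caps that hyperplanes cut from it are hyperbolic half-spaces. Above a Euclidean ball of radius $R$ there is room for about $R^d$ disjoint caps of unit width. Seen from height $R^2$ they lie at hyperbolic distance about $\log R$, so their number is exponential in their distance. This is the growth used in \cite{HM}. Our proofs need only the following elementary form of the picture.

\subsection{Caps}

Throughout the lower bound $d$ is larger than a universal constant, $K=d^{10}$, and $|\cdot|$ is the Euclidean norm.

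\begin{lemma}\label{lem:cap}
Let $q$ be a quadratic whose Hessian lies between $\Id$ and $K\,\Id$. Let $|t|\le K^2$, and let $\phi$ be convex and $1$-Lipschitz with $\phi(0)=0$. Then the convex function
\begin{equation}\label{eq:cap}
c(x)=q(z)+\langle\nabla q(z)-t,\,x-z\rangle+2K^2+\phi(x-z)
\end{equation}
is larger than $q(x)$ when $|x-z|\le1$ and smaller than $q(x)$ when $|x-z|\ge3K^2$.
\end{lemma}

\begin{proof}
With $s=|x-z|$ we have
\[
2K^2-(K^2+1)s-Ks^2/2\le c(x)-q(x)\le2K^2+(K^2+1)s-s^2/2.
\]
The left side is positive for $s\le1$ and the right side is negative for $s\ge3K^2$.
\end{proof}

By taking a maximum, a player can therefore plant unrelated convex functions at any collection of well-separated points.

\subsection{Why Two Surveyors Cannot Plan Ahead}

This subsection is informal. Two surveyors are looking for a boundary stone, and they speak by telephone. Each has half of the measurements that determine the right valley. Each also has a thick atlas with half of the measurements for a great many valleys, and these determine the right field, and so on. Only the pages for the right valley fit together, but neither surveyor can tell from her own atlas which pages those are.

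Could they save time by discussing fields while they are still working out the valley? A short call can say something about only a small fraction of the pages. If the right page were among them, the surveyors would already have a shortlist of valleys. We will show that making a shortlist is essentially as hard as finding the valley. So when they arrive, they have to start over.

\section{Optimization with Two Players}\label{sec:model}

\begin{definition}
In the \emph{two-player optimization task}, Alice holds $f$ and Bob holds $g$, both convex and $1$-Lipschitz on $\R^d$. They must output a point $x$ of the unit ball with
\[
f(x)+g(x)\le\min_{|y|\le1}\,(f(y)+g(y))+\epsilon.
\]
\end{definition}

\begin{definition}
A deterministic \emph{protocol} is a binary tree in which each internal node belongs to one player, who chooses a child as a function of her input. Each leaf carries an output, and the cost is the depth of the tree. A randomized protocol is a distribution over deterministic ones. Unless stated otherwise it must be correct with probability at least $2/3$ on every input.
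\end{definition}

The inputs that reach a given node form a \emph{rectangle}, that is, a product of a set of Alice's inputs and a set of Bob's. Our bound is unchanged if only one player has to learn the output, since she can announce it with $O(d\log(d/\epsilon))$ more bits. Tsitsiklis and Luo normalize on a cube, which affects $\epsilon$ by a factor polynomial in $d$. For comparison, their bounds are as follows.

\begin{thm}[from \cite{TL}]
The deterministic cost of minimizing a sum of two Lipschitz convex functions on $[0,1]^d$ is $\Omega(d\log(1/\epsilon))$ and $O\big(d^2\log(1/\epsilon)(\log d+\log(1/\epsilon))\big)$.
\end{thm}

We will prove the following.

\begin{thm}\label{thm:main}
Let $2^{-2^d}\le\epsilon\le d^{-3}$. Every randomized protocol for the two-player optimization task has cost
\[
\Omega\left(\frac{d^2}{\log d}+\frac{d^2\log(1/\epsilon)}{\log^4d}\right).
\]
Every deterministic protocol also has cost $\Omega(d^2)$.
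\end{thm}

\section{The Task at a Single Scale}\label{sec:one}

\subsection{The Resolvent Game}

\begin{definition}
Let $10\ln n\le m\le n/4$ be integers $m,n$, and put $r=1-1/m$. In the \emph{resolvent game} Alice and Bob hold $n\times n$ unitary matrices $A$ and $B$. They must output a number within $1/(20n)$ of
\[
\rho(A,B)=\big((\Id-rAB)^{-1}\big)_{11}.
\]
\end{definition}

Note that $|\rho|\le m$. The players can win by summing $\tilde O(m)$ terms of the Neumann series, passing a vector back and forth for each term. They cannot do much better.

\begin{thm}\label{thm:res}
For large $n$, the resolvent game has deterministic cost $\Omega(nm)$ and randomized cost $\Omega(nm/\log n)$.
\end{thm}

Write $W_{I,J}$ for the submatrix of $W$ with rows $I$ and columns $J$. Let $\Lambda(W)$ be the matrix of all $m\times m$ minors of $W$, and let $\chi(W)=\operatorname{tr}\Lambda(W)$. By the Cauchy--Binet formula $\Lambda(AB)=\Lambda(A)\Lambda(B)$, and $\Lambda$ maps unitary matrices to unitary matrices. We use three standard properties of Haar measure.

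\begin{fact}\label{fact:haar}
Let $W$ be Haar distributed on $U(n)$.
\begin{enumerate}
\item[(a)] For each $k$, the $k\times k$ minors of $W$ are orthogonal in $L^2$, and each has second moment $1/\binom nk$. In particular $\E|\chi(W)|^2=1$.
\item[(b)] For $k\ge0$, the expectation $\E[\chi(W)\overline{\operatorname{tr}W^k}]$ is $(-1)^{m-1}$ if $k=m$, and $0$ otherwise.
\item[(c)] There is a universal $c>0$ such that, if a closed set $G\subseteq U(n)$ has measure at least $1/2$, then $W$ is within Frobenius distance $s$ of $G$ with probability at least $1-2e^{-cns^2}$.
\end{enumerate}
\end{fact}

Part (a) is Schur orthogonality for the $k$th exterior power. In (b), the case $k\ne m$ follows on multiplying $W$ by a phase. For $k=m$, the power sum $\operatorname{tr}W^m$ equals $\sum_{j<m}(-1)^js_{(m-j,1^j)}(W)$, these Schur functions are orthonormal, and the last one is $\chi$; see \cite{DE}. Part (c) is concentration of measure on the unitary group \cite{MM}.

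\subsection{Minors Average Out on Large Sets}

\begin{lemma}\label{lem:minors}
Put $\eta=2e^{-m/5}$ and $\delta=e^{-cnm/32}$. For large $n$, Haar distributed $A$, and every measurable $\mathcal A\subseteq U(n)$,
\[
\big\|\E[\mathbf 1_{\mathcal A}(A)\,\Lambda(A)]\big\|_F\le\eta\Pr[\mathcal A]+\delta .
\]
\end{lemma}

\begin{proof}
By duality it is enough to bound $|\E[\mathbf 1_{\mathcal A}P]|$, where
\[
P(A)=\sum_{|I|=|J|=m}a_{I,J}\det A_{I,J},\qquad\sum|a_{I,J}|^2=1 .
\]
We will show that $P$ is small on a whole neighborhood of a typical matrix. The Laplace expansion of the determinant of a sum gives, for every matrix $X$,
\[
P(A+X)=\sum_{j=0}^m\ \sum_{|S|=|S'|=j}P_{S,S'}(A)\det X_{S,S'},
\qquad
P_{S,S'}(A)=\sum_{I\supseteq S,\ J\supseteq S'}\pm\,a_{I,J}\det A_{I\setminus S,\,J\setminus S'},
\]
where the signs depend only on the index sets. The minors in one $P_{S,S'}$ are distinct, and each pair $(I,J)$ contains $\binom mj^2$ pairs $(S,S')$ of size $j$. So Fact~\ref{fact:haar}(a) gives
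\[
\sum_{|S|=|S'|=j}\E|P_{S,S'}(A)|^2=\binom mj\frac{\binom m{m-j}}{\binom n{m-j}}\le\binom mj\Big(\frac mn\Big)^{m-j}\le\binom mj4^{-(m-j)} .
\]
Hence $Z(A)=\sum_{S,S'}4^{-|S|}|P_{S,S'}(A)|^2$ has mean at most $2^{-m}$, and the closed set $G=\{Z\le2\cdot2^{-m}\}$ has measure at least $1/2$. By Cauchy--Schwarz and then Cauchy--Binet,
\[
|P(A+X)|^2\le Z(A)\sum_{S,S'}4^{|S|}|\det X_{S,S'}|^2\le Z(A)\det(\Id+4X^*X)\le Z(A)\,e^{4\|X\|_F^2}.
\]
Thus $|P|^2\le2\cdot2^{-m}e^{m/4}\le\eta^2$ at every matrix within distance $\sqrt m/4$ of $G$. By Fact~\ref{fact:haar}(c), the remaining unitary matrices have measure at most $2e^{-cnm/16}$. On them we use $|P(A)|\le\|\Lambda(A)\|_F\le n^{m/2}$. Their contribution is at most $2n^{m/2}e^{-cnm/16}$, which is at most $\delta$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Let $A$ and $B$ be independent and Haar distributed, so that $W=AB$ is Haar distributed too. Consider a deterministic protocol of cost $C$ whose output $Y$ satisfies\footnote{We may assume that all rectangles are measurable, because the players can first move $A$ and $B$ to a finite net so fine that $\rho$ changes negligibly.}
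\begin{equation}\label{eq:mse}
|Y|\le m\qquad\text{and}\qquad\E|Y-\rho|^2\le(8n)^{-2}.
\end{equation}
We have $\rho=\sum_kr^k(W^k)_{11}$. Conjugating by a permutation matrix preserves both $\chi$ and Haar measure, so Fact~\ref{fact:haar}(b) yields
\[
\big|\E[\chi(W)\bar\rho\,]\big|=\Big|\frac1n\sum_kr^k\,\E[\chi(W)\overline{\operatorname{tr}W^k}]\Big|=\frac{r^m}n\ge\frac1{4n}.
\]
Since $\E|\chi|^2=1$, Cauchy--Schwarz gives $|\E[\chi(W)\bar Y]|\ge1/(8n)$.

On the other hand, $\chi(W)=\operatorname{tr}(\Lambda(A)\Lambda(B))$. So for each rectangle $\mathcal A\times\mathcal B$, independence and Lemma~\ref{lem:minors} give
\[
\big|\E[\mathbf 1_{\mathcal A\times\mathcal B}\,\chi(W)]\big|\le(\eta\Pr[\mathcal A]+\delta)(\eta\Pr[\mathcal B]+\delta)\le\eta^2\Pr[\mathcal A\times\mathcal B]+3\delta .
\]
The leaves partition the inputs into at most $2^C$ rectangles, and $Y$ is constant on each. As $m\eta^2\le n^{-3}$, we obtain
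\[
\frac1{8n}\le n^{-3}+3m\,2^C\delta ,
\]
and therefore $C=\Omega(nm)$.

A correct deterministic protocol satisfies \eqref{eq:mse} once its output is projected to the disk of radius $m$. Given a randomized protocol, run it $O(\log n)$ times, take medians of the real and imaginary parts, and project. The error is at most $\sqrt2/(20n)$ except with probability $n^{-6}$, so some fixed choice of the coins satisfies \eqref{eq:mse}.
\end{proof}

\subsection{From Resolvents to Convex Functions}

Call a matrix \emph{admissible} if it is symmetric, has integer entries, and lies between $\Id$ and $K\,\Id$. When Alice and Bob hold matrices $H_A$ and $H_B$ we write $H=H_A+H_B$.

\begin{cor}\label{cor:quad}
Each task below has the stated deterministic cost. Its randomized cost is at least that bound divided by $\log d$.
\begin{enumerate}
\item[(a)] The two-player optimization task with $\epsilon\le d^{-3}$ costs $\Omega(d^2)$.
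\item[(b)] Let $\kappa\ge(50\ln d)^2$. Suppose the players hold convex quadratics whose sum has condition number at most $\kappa$ and minimizer $x^0$. Finding a point within $d^{-2}|x^0|$ of $x^0$ costs $\Omega(d\min\{\sqrt\kappa,d\})$.
\item[(c)] Suppose they hold admissible $H_A,H_B$, and Alice holds $b'\in\R^d$ with $|b'|\le1$. Finding a point within $K^{-2}$ of $H^{-1}b'$ costs $\Omega(d^2)$.
\end{enumerate}
\end{cor}

\begin{proof}
We reduce from the resolvent game with $n=\lfloor d/4\rfloor$. Take $m=\lfloor n/4\rfloor$ in (a) and (c), and $m=\lfloor\min\{n,\sqrt\kappa\}/4\rfloor$ in (b). Regard the first $4n$ real coordinates as a pair $(u,v)\in\mathbb C^n\times\mathbb C^n$. From $|u|\le|u-rAv|+r|v|$ and $|v|\le|v-Bu|+|u|$ we get
\begin{equation}\label{eq:stable}
\max\{|u|,|v|\}\le m\,\big(|u-rAv|+|v-Bu|\big).
\end{equation}
Let $x^0=(u^0,v^0)$ solve $u-rAv=e_1$ and $v=Bu$, with any leftover coordinates equal to zero. Then $u^0_1=\rho(A,B)$ and $|x^0|\le\sqrt2\,m$.

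(a) Take $f=|u-rAv-e_1/(2m)|/\sqrt2$ and $g=|v-Bu|/\sqrt2$. These are convex and $1$-Lipschitz, and both vanish at $x^0/(2m)$, which lies in the unit ball. By \eqref{eq:stable}, an $\epsilon$-minimizer satisfies $|2mu_1-\rho|\le2\sqrt2\,m^2\epsilon\le1/(20n)$.

(b) Take $f=\frac12|u-rAv-e_1|^2$ and $g=\frac12|v-Bu|^2$, and add $\frac12x_i^2$ to $f$ for each leftover coordinate. Their Hessians $H_A^0,H_B^0$ have norm at most $2$, and by \eqref{eq:stable} the sum $H^0$ is at least $\Id/(4m^2)$. So the condition number is at most $16m^2\le\kappa$. The minimizer is $x^0$, and $d^{-2}|x^0|\le1/(20n)$.

(c) Use the quadratics of (b). Then $H^0x^0=b^0$, where $b^0=-\nabla f(0)$ is known to Alice and $|b^0|\le\sqrt2$. Put $b'=b^0/2$. Alice rounds the entries of $d^9H_A^0$ to the nearest integers and adds $d\,\Id$, and Bob does likewise. The results are admissible, and $H=d^9H^0+\Delta$ with $0\preceq\Delta\preceq3d\,\Id$. Since $H^0\succeq d^{-2}\Id$,
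\[
|2d^9H^{-1}b'-x^0|=|H^{-1}\Delta x^0|\le d^{-7}\cdot3d\cdot d .
\]
So a point within $K^{-2}$ of $H^{-1}b'$ determines $\rho$ to within $4d^{-5}\le 1/(20n)$.
\end{proof}

\section{The Task at Many Scales}\label{sec:many}

Fix the parameters
\[
T=\lfloor c_1d^2/\log d\rfloor,\qquad M=\lceil C_1\log^2d\rceil,\qquad Q=K^6,\qquad R=Q^{M+2},\qquad N=K^{20d},
\]
where $c_1$ is a small and $C_1$ a large universal constant. Thus $\log R=O(\log^3d)$. A \emph{site} is a vector $z\in\Z^d$ with $|z|\le R/4$, and a \emph{tilt} is a vector $t\in\Z^d$ with $|t|\le K^2$.

A \emph{system} consists of an admissible $H_A$ and a vector $b\in\Z^d$ for Alice, and an admissible $H_B$ for Bob, such that the coordinatewise floor $\zs=\lfloor H^{-1}b\rfloor$ is a site. Then $t^\star=H\zs-b$ has norm at most $2K\sqrt d$, so it is a tilt. Also $|b|\le KR$, so there are finitely many systems.

\subsection{The Shortlist Game}

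\begin{definition}
In the \emph{shortlist game} the players receive a system and exchange at most $T$ bits. Then each privately writes down at most $N$ sites. They win if $\zs$ is on either list.
\end{definition}

\begin{lemma}\label{lem:list}
There is a distribution $\nu$ on systems under which every strategy wins the shortlist game with probability at most $9/10$.
\end{lemma}

A list of size $N$ is too long to search. But at most scales it branches very little, and we can hide a linear system at a random scale.

\begin{proof}
If the lemma fails, the minimax theorem gives a randomized strategy that wins with probability at least $9/10$ on every system. We use it to solve the task in Corollary~\ref{cor:quad}(c). Let $x'=H^{-1}b'$, so that $|x'|\le1/2$.

\emph{Hiding the input.} The players publicly draw independent uniform elements
\[
j\in\{1,\dots,M\},\qquad y\in[-Q^{M+1},Q^{M+1}]^d,\qquad u\in[0,1]^d .
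\]
Define $w=y+Q^jx'$ and
\[
b=\lfloor Hw+u\rfloor=\lfloor H_Ay+H_By+Q^jb'+u\rfloor .
\]
Then $|H^{-1}b-w|\le\sqrt d/2$ and $|\zs-w|\le d$, so this defines a system. Bob sends $H_By$ to within $1/(200d)$ in each coordinate. Because $u$ is uniform, Alice computes $b$ correctly except with probability $0.01$. She sends it to Bob, and they play the shortlist game.

Given $j$, the law of $w$ is within $\sqrt d/Q\le0.01$ in total variation of the uniform law on the cube. So at the price of $0.02$ in probability we may assume that $b$ is correct and that $w$, $\zs$ and the lists are independent of $j$.

\emph{Thinning the lists.} With probability at least $0.9$ some list contains $\zs$. Fix that list, and let $n_i$ be the number of its points within distance $2Q^i$ of $\zs$. Since $1\le n_0\le\dots\le n_M\le N$, we have $n_j/n_{j-1}\le N^{10/M}$ with probability at least $0.9$ over $j$. Moreover $|y-\zs|\le Q^j/2+d$, which gives the inclusions of balls
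\[
B(\zs,2Q^{j-1})\subseteq B(y,Q^j)\subseteq B(\zs,2Q^j).
\]
Each player draws $S=\lceil5N^{10/M}\rceil$ independent uniform samples from the part of her list in $B(y,Q^j)$, if that part is nonempty. Except with probability $e^{-5}<0.01$, some sample $z$ is within $2Q^{j-1}$ of $\zs$. Such a sample satisfies $|Hz-b|\le K^2Q^{j-1}$.

\emph{Testing the samples.} The players publicly draw $k=\lceil\log_d(200S)\rceil=O(1+d/M)$ uniform vectors $\xi\in\{1,\dots,d\}^d$ and exchange the integer vectors $H_A\xi$ and $H_B\xi$. A sample $z$ survives if $|\langle\xi,Hz-b\rangle|\le K^3Q^{j-1}$ for all $k$ vectors, which its owner can check. The sample found above survives. A sample with $\|Hz-b\|_\infty>2K^3Q^{j-1}$ passes each test with probability at most $1/d$: after the other coordinates of $\xi$ are fixed, at most one value of the relevant coordinate works. So except with probability $0.01$ no such sample survives, and every survivor has $|z-w|\le K^4Q^{j-1}$. A player announces a survivor, and the output $(z-y)/Q^j$ is within $K^4/Q=K^{-2}$ of $x'$.

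The total failure probability is at most $0.24$, and the cost is
\[
T+O(d\log R+kd\log d)=T+O\big(dM\log d+d^2\log d/M\big).
\]
For $c_1$ small, $C_1$ large and then $d$ large, this contradicts Corollary~\ref{cor:quad}(c).
\end{proof}

\subsection{The Nested Game}

An \emph{atlas of depth $0$} is a fixed symbol. For $\ell\ge1$, an \emph{atlas of depth $\ell$} for a player consists of her part of a system and a table with one entry for each site. An entry of Alice's table is either blank or a pair consisting of a tilt and an atlas of depth $\ell-1$. An entry of Bob's table is either blank or an atlas of depth $\ell-1$.

Put $p=K^{-5d}$. We define distributions $\mu_\ell$ on pairs of atlases, and a \emph{path} for each pair drawn. At depth $0$ the path is empty. To draw from $\mu_\ell$:
\begin{enumerate}
\item Draw a system from $\nu$.
\item Fill both tables with independent \emph{decoys}. Each entry is blank with probability $1-p$. Otherwise its atlas is drawn from that player's marginal of $\mu_{\ell-1}$, and in Alice's table its tilt is independent and uniform.
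\item Draw $(\tau_A,\tau_B)$ from $\mu_{\ell-1}$. Overwrite the entry at $\zs$ with $(t^\star,\tau_A)$ for Alice and with $\tau_B$ for Bob.
\end{enumerate}
The path is $\zs$ followed by the path of $(\tau_A,\tau_B)$.

\begin{definition}
In the \emph{nested game} of depth $\ell$ the players receive a pair from $\mu_\ell$ and must output its path. Their \emph{loss} is $\ell T$ if they are wrong. Otherwise it is the smaller of $\ell T$ and the number of bits sent. Let $V_\ell$ be the least expected loss of a deterministic protocol.
\end{definition}

By averaging, random coins cannot bring the expected loss below $V_\ell$.

\begin{thm}\label{thm:nested}
For $L\le2^d$ we have $V_L\ge LT/20$.
\end{thm}

Hamilton and Moitra control their player's posterior by passing to a transparent game in which she is told extra information. We make a similar move. Just before the conversation begins to depend on the entries at $\zs$, we reveal the top system to both players. What remains is almost exactly the game of depth $\ell-1$.

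\begin{proof}
Put $\theta=1/(60L)\ge K^{-d}$. We show that $V_\ell\ge V_{\ell-1}+T/20$ for $1\le\ell\le L$. Fix an optimal deterministic protocol of depth parameter $\ell$. Its \emph{decoy run} is its execution on the atlases produced by steps 1 and 2 alone.

\emph{Few sites are exposed.} Fix the system. The tables that reach a node $\pi$ form a rectangle. Let $w_A(\pi)$ and $w_B(\pi)$ be the probabilities of its two sides under step 2, so the decoy run reaches $\pi$ with probability $w_A(\pi)w_B(\pi)$. Call $\pi$ \emph{rare} for Alice if $w_A(\pi)<\theta2^{-T}$. If it is not, define for each site $z$ and possible entry $e$
\[
\alpha^A_{\pi,z}(e)=\frac{\Pr[\text{her decoy table lies in her side of the rectangle}\mid\text{its entry at $z$ is }e]}{w_A(\pi)} .
\]
Say that $z$ is \emph{exposed} for Alice at $\pi$ if $\pi$ is not rare for her and, for some tilt $t$,
\[
\E_{\tau_A}\big|\alpha^A_{\pi,z}(t,\tau_A)-1\big|>\theta ,
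\]
where $\tau_A$ follows her marginal of $\mu_{\ell-1}$. Make the same definitions for Bob, without tilts. A player can compute her exposed sites from $\pi$ and her own part of the system. At the root all the ratios equal $1$, so nothing is exposed.

Suppose $\pi$ is not rare for a player, and condition her decoy table on her side of the rectangle. The relative entropy of the result with respect to the prior is at most $\ln(2^T/\theta)\le d^3$. The prior is a product measure, so this also bounds the sum over sites of the relative entropies of the single entries. There are at most $K^{3d}$ tilts. Hence, by Bayes' rule, the law of an exposed entry has moved by at least $p\theta K^{-3d}\ge K^{-9d}$ in $\ell^1$. Pinsker's inequality now shows that at most $2d^3K^{18d}$ sites are exposed for her at $\pi$. This bound does not depend on the number of sites.

\emph{The right site is exposed late.} Stop the decoy run at the first node $\pi$ that has depth $T$, or is a leaf, or has a child at which $\zs$ is exposed for either player. Set $s(\pi)=T$ if $\pi$ has depth $T$ or is a leaf whose output does not begin with $\zs$. Otherwise set $s(\pi)=0$.

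Consider the following strategy for the shortlist game. The players privately draw decoy tables and run the protocol for at most $T$ bits. Each lists the sites exposed for her at the children of the visited nodes of depth less than $T$, together with the first site of the output if the protocol has halted. Each list has at most $1+4Td^3K^{18d}\le N$ elements. Whenever this strategy loses, the stopping node has $s(\pi)=T$. So Lemma~\ref{lem:list} gives
\begin{equation}\label{eq:credit}
\E[s(\pi)]\ge T/10 ,
\end{equation}
where the expectation is over the system and the decoy run.

\emph{The rest is a fresh game.} Fix the system again, and fix a stopping node $\pi$ that is rare for neither player. Then $\zs$ is not exposed at $\pi$, since otherwise the run would have stopped at its parent. Write $\alpha^A=\alpha^A_{\pi,\zs}(t^\star,\tau_A)$ and $\alpha^B=\alpha^B_{\pi,\zs}(\tau_B)$. Given the pair $(\tau_A,\tau_B)$ of step 3, the real run reaches $\pi$ with probability exactly
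\[
w_A(\pi)\,w_B(\pi)\,\alpha^A\alpha^B .
\]

Build the system and $\pi$ into a protocol for the game of depth $\ell-1$, as follows. On input $(\tau_A,\tau_B)$, each player writes her entry at $\zs$ as in step 3. She privately draws the other entries from the decoy law, conditioned on the table lying in her side of the rectangle, or arbitrarily if that is impossible. The players continue the original protocol from $\pi$ and drop the first site of its output. Let $\Psi(\tau_A,\tau_B)$ be $s(\pi)$ plus the expected loss of this continuation. Then $0\le\Psi\le\ell T$, and $\E_{\mu_{\ell-1}}\Psi\ge s(\pi)+V_{\ell-1}$.

Conditioned on $(\tau_A,\tau_B)$ and on reaching $\pi$, the real run proceeds with the same law as this continuation. Its loss is at least $s(\pi)$ plus the loss of the continuation. Indeed, a wrong output costs the full $\ell T$, and if the output is right then $s(\pi)$ is at most the depth of $\pi$. Nonnegative numbers satisfy $\alpha^A\alpha^B\ge1-|\alpha^A-1|-|\alpha^B-1|$, and each of the two error terms involves only one marginal of $\mu_{\ell-1}$. So the runs through $\pi$ contribute at least
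\[
w_A(\pi)w_B(\pi)\,\E_{\mu_{\ell-1}}[\alpha^A\alpha^B\Psi]\ge w_A(\pi)w_B(\pi)\,\big(s(\pi)+V_{\ell-1}-2\theta\ell T\big)
\]
to the expected loss.

For a fixed system there are at most $2^T$ stopping nodes, and none is an ancestor of another. The rare ones therefore have total decoy probability at most $\theta$, and omitting them from the sum loses at most $\theta\ell T$. Summing over stopping nodes, averaging over the system and using \eqref{eq:credit},
\[
V_\ell\ge V_{\ell-1}+T/10-3\theta\ell T\ge V_{\ell-1}+T/20 .\qedhere
\]
\end{proof}

\subsection{Proof of the Main Theorem}

It remains to turn atlases into convex functions. An atlas of depth $0$ gives the function $|x|$. For a deeper atlas, let
\[
q(x)=\tfrac12x^\top H_Ax-b^\top x\quad\text{for Alice},\qquad q(x)=\tfrac12x^\top H_Bx\quad\text{for Bob}.
\]
Let $\bar q$ be the supremum of the tangent planes to $q$ at points of $B(0,R)$. It is convex and $2KR$-Lipschitz, and it equals $q$ on that ball. For each nonblank site $z$ form the cap \eqref{eq:cap}, where $\phi$ is the function of the atlas stored at $z$ and $t$ is the stored tilt ($t=0$ for Bob). Let $F$ be the maximum of $\bar q$ and all these caps. It is convex, with Lipschitz constant at most $2KR+K^2+1\le R^2$. The function of the atlas is
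\[
x\mapsto R^{-3}\big(F(Rx)-F(0)\big).
\]
This is convex and $1$-Lipschitz and vanishes at $0$, as the recursion requires.

Call a pair drawn from $\mu_\ell$ \emph{separated} if, at every level of its path, neither table has another nonblank site within distance $K^3$ of the site on the path.

\begin{lemma}\label{lem:embed}
Let $f,g$ be the functions of a separated pair with path $z_1,\dots,z_\ell$, and let $x^\circ=\sum_iR^{-i}z_i$. Then $|x^\circ|\le1/3$, and for all $x\in\R^d$,
\[
(f+g)(x)\ge(f+g)(x^\circ)+R^{-2\ell}|x-x^\circ| .
\]
\end{lemma}

\begin{proof}
The bound on $|x^\circ|$ follows from $|z_i|\le R/4$. The inequality is clear for $\ell=0$, and we induct. Let $f',g'$ be the functions of the pair stored at $z_1$, and let $x'=Rx^\circ-z_1$ be the minimizer of their sum. By Lemma~\ref{lem:cap} and separation, on $B(z_1,1)$ each player's $F$ equals her cap at $z_1$. The linear terms of these two caps cancel, because their slopes add up to $Hz_1-b-t^\star=0$. So on that ball
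\[
(F_A+F_B)(y)=\text{constant}+(f'+g')(y-z_1).
\]
By induction, $F_A+F_B$ grows at rate at least $R^{-2(\ell-1)}$ in every direction from the interior point $z_1+x'$. By convexity the same growth holds on all of $\R^d$. Rescaling multiplies the rate by $R^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Corollary~\ref{cor:quad}(a) gives the bounds $\Omega(d^2/\log d)$ and $\Omega(d^2)$. Put
\[
L=\left\lfloor\frac{\log(1/\epsilon)}{4\log R}\right\rfloor\le2^d .
\]
If $L=0$ then $\log(1/\epsilon)=O(\log^3d)$ and there is nothing more to prove. Otherwise, take an optimization protocol of cost $C$ and use it to play the nested game of depth $L$.

A pair from $\mu_L$ fails to be separated with probability at most $2Lp(3K^3)^d\le0.01$. Each player builds the function of her atlas, and they run the protocol. Since $\epsilon\le R^{-4L}$, Lemma~\ref{lem:embed} shows that on a separated pair an $\epsilon$-minimizer is within $R^{-2L}$ of $x^\circ$. They recover the path by multiplying by $R$, recording and subtracting the nearest integer vector, and repeating. Each rounding is correct, because the tail of the sum has norm at most $1/3$ and the error is at most $R^{-L}<1/6$.

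Taking the most frequent path over a constant number of runs reduces the failure probability on separated pairs to $0.01$. The expected loss is then at most $O(C)+0.02\,LT$. By Theorem~\ref{thm:nested} it is at least $0.05\,LT$. Therefore
\[
C=\Omega(LT)=\Omega\left(\frac{d^2\log(1/\epsilon)}{\log^4d}\right).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} Y. Arjevani and O. Shamir. Communication complexity of distributed convex learning and optimization. NeurIPS, 2015.
\bibitem{BJKS} Z. Bar-Yossef, T. S.~Jayram, R. Kumar and D. Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J. Comput. Syst. Sci.} 68, 2004.
\bibitem{BV} D. Bertsimas and S. Vempala. Solving convex programs by random walks. \emph{J. ACM} 51, 2004.
\bibitem{BHSW} M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. COLT, 2020.
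\bibitem{Cr} C. Criscitiello. Tight lower bounds for Lipschitz geodesically convex optimization on hyperbolic space. arXiv:2610.26815, 2026.
\bibitem{CB22} C. Criscitiello and N. Boumal. Negative curvature obstructs acceleration for strongly geodesically convex optimization, even with exact first-order oracles. COLT, 2022.
\bibitem{CB23} C. Criscitiello and N. Boumal. Curvature and complexity: Better lower bounds for geodesically convex optimization. COLT, 2023.
\bibitem{DKS} Y. Dagan, G. Kur and O. Shamir. Space lower bounds for linear prediction in the streaming model. COLT, 2019.
\bibitem{DE} P. Diaconis and S. Evans. Linear functionals of eigenvalues of random matrices. \emph{Trans. Amer. Math. Soc.} 353, 2001.
\bibitem{GKKRW} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz and R. de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. STOC, 2007.
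\bibitem{GLP} M. Ghadiri, Y. T. Lee, S. Padmanabhan, W. Swartworth, D. Woodruff and G. Ye. Improving the bit complexity of communication for distributed convex optimization. STOC, 2024.
\bibitem{HM} L. Hamilton and A. Moitra. A no-go theorem for acceleration in the hyperbolic plane. arXiv:2101.05657, 2021.
\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13, 1995.
\bibitem{KR} B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. STOC, 2011.
\bibitem{KA} J. Korhonen and D. Alistarh. Towards tight communication lower bounds for distributed optimisation. NeurIPS, 2021.
\bibitem{MM} E. Meckes and M. Meckes. Spectral measures of powers of random matrices. \emph{Electron. Commun. Probab.} 18, 2013.
\bibitem{Ni} N. Nisan. The communication complexity of threshold gates. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, vol.~1, 1993.
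\bibitem{NW} N. Nisan and A. Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.} 22, 1993.
\bibitem{TL} J. Tsitsiklis and Z.-Q. Luo. Communication complexity of convex optimization. \emph{J. Complexity} 3, 1987.
\bibitem{VWW} S. Vempala, R. Wang and D. Woodruff. The communication complexity of optimization. SODA, 2020.
\bibitem{Wu} W. Wu, H. Zhang, C. Zhang, Y. Li, C. Zheng, C. Fang, H. Li and Z. Lin. Geodesically convex optimization in hyperbolic space: Matching lower bounds. arXiv:2610.12184, 2026.
\end{thebibliography}

\appendix
\section{An Upper Bound on the Communication}

The protocol of \cite{TL} pays a second factor of $\log(1/\epsilon)$ because it sends subgradients to high precision. Only the leading digits of their sum matter, and randomized comparisons find those cheaply.

\begin{thm}\label{thm:upper}
Let $\epsilon\le1/2$ and $\lambda=\log_2(2d\log_2(1/\epsilon))$. The two-player optimization task has a randomized protocol of cost $O(d^2\log(1/\epsilon)\,\lambda^2)$.
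\end{thm}

\begin{proof}
We use two known results. First, the players can compare two $k$-bit integers with error probability $\gamma$ using $O(\log(k/\gamma))$ bits \cite{Ni}. Second, a convex body with centroid $0$ and identity covariance lies between $B(0,1)$ and $B(0,2d)$ \cite{KLS}, and any half-space within distance $s$ of the origin contains at least a $1/e-s$ fraction of its volume \cite{BV}.

The players maintain a public convex body, initially the unit ball. At step $i$ they choose coordinates $x=x_i+Uy$ in which it has centroid $0$ and identity covariance. Here $\|U\|\le1$, since the body lies in the unit ball. In these coordinates they take subgradients $v_A,v_B$ at $x_i$, each of norm at most $1$. They then compute a public vector $\tilde v$ with
\[
|\tilde v-(v_A+v_B)|\le\frac{|\tilde v|}{40d}+\frac{\epsilon}{8d}.
\]
To do so, each rounds her coordinates to multiples of $\epsilon/(8d^2)$. Each coordinate of the rounded sum is then located by binary search among $0$ and the signed powers of $1+1/(40d)$. There are $O(d\log(d/\epsilon))$ relevant candidates, so this takes $O(\lambda)$ comparisons of $O(\log(d/\epsilon))$-bit integers per coordinate.

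They discard the points with $\langle\tilde v,y\rangle\ge|\tilde v|/20$, and stop if nothing remains. The volume shrinks by a factor of at most $1-1/e+1/20<3/4$. Since $|y|\le2d$, a discarded point has $\langle v_A+v_B,y\rangle\ge-\epsilon/4$, so its value is at least $(f+g)(x_i)-\epsilon/4$.

Shrink the unit ball toward a minimizer by the factor $\epsilon/16$. Every point of the resulting ball is $(\epsilon/4)$-optimal, and by comparing volumes one of them is discarded within $O(d\log(1/\epsilon))$ steps. Hence some $x_i$ is $(\epsilon/2)$-optimal. The players round $f(x_i)-f(0)$ and $g(x_i)-g(0)$ to multiples of $\epsilon/4$ and find the smallest rounded sum, with one comparison per step. The corresponding point is $\epsilon$-optimal.

In all there are $O(d^2\log(1/\epsilon)\lambda)$ comparisons. With $O(\lambda)$ bits for each, all of them are correct with probability at least $2/3$.
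\end{proof}

\end{document}
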